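\documentclass[a4paper]{amsart}
\usepackage[margin=3.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\Aff}{\mathbb{A}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\w}{\mathsf{w}}
\newcommand{\eps}{\epsilon}
\newcommand{\tr}{\rightsquigarrow}
\newcommand{\stsum}{\sideset{}{^{*}}\sum}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Ext}{Ext}
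\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Boxes, quintics and multibananas]{Boxes, quintics and multibananas: Toric models for compact Donaldson-Thomas theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The numerical Donaldson-Thomas partition functions of several projective Calabi-Yau threefolds with $b_1=0$ are expressed, in all curve classes, as sums over pairs of monomial ideals on a toric threefold.
They include the quintic, and a threefold with multibanana fibres for which every invariant is a finite sum.
The proof shows that every blow-up of $\PP^3$ along a smooth curve can be made toric by deformations and conifold transitions.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Donaldson-Thomas invariants of projective threefolds}

Let $Y$ be a smooth complex projective threefold. The Hilbert scheme $\Hilb^{\beta,n}(Y)$ of subschemes with curve class $\beta$ and holomorphic Euler characteristic $n$ carries a virtual class of dimension $d_\beta:=-K_Y\cdot\beta$ \cite{Tho,MNOP1}. Homology and cohomology will always have rational coefficients. If $\mathcal Z$ is the universal subscheme and $\gamma\in H^*(Y)$, we have the inhomogeneous class
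\[
\tau(\gamma):=\int_Y \ch(\O_{\mathcal Z})\,\gamma\ \in H^*\big(\Hilb^{\beta,n}(Y)\big).
\]
For a polynomial $\Phi$ in the homogeneous components of such classes, put
\[
Z_\beta(Y\,|\,\Phi):=\sum_n q^n\int_{[\Hilb^{\beta,n}(Y)]^{\vir}}\Phi .
\]
The \emph{Donaldson-Thomas (DT) partition function} of a Calabi-Yau threefold $X$ is $Z(X):=\sum_\beta Z_\beta(X|1)\,Q^\beta$, and its reduced form is $Z'(X):=Z(X)/Z_0(X|1)$.

On a toric threefold these integrals are sums over configurations of boxes \cite{MNOP1,MNOP2}. A projective Calabi-Yau threefold has no torus action, and box counting has typically reached only some of its curve classes. Bryan obtained the fibre classes of the banana manifold in this way \cite{Bry}, and classes of degree one over the base are studied in \cite{Lei20,Pie}. A conjectural vertex formalism for part of the curve classes of the mirror quintic was proposed in \cite{HJKOV}. In his work on local multibananas, Leigh \cite[\S1.1]{Lei24} notes the lack of a full calculation of $Z(X)$ for even one proper Calabi-Yau threefold with $b_1=0$.

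Recursive methods do exist. The schemes of Maulik and Pandharipande \cite{MP} and of Pandharipande and Pixton \cite{PP} treat the quintic by degenerating it and repeatedly inverting the relation between relative and absolute invariants. Our aim is a formula which has no such inversions and uses only the toric vertex.

\subsection{Toric models}\label{sec:models}

\begin{defn}\label{def:model}
Let $Y$ and $Y'$ be smooth projective threefolds with $h^{2,0}=0$. A \emph{transition} $Y\tr Y'$ consists of a projective morphism from a smooth fourfold to a smooth curve, a fibre $Y_0$ with at worst nodes, and deformation equivalences of $Y$ with the nearby fibres and of $Y'$ with a projective small resolution of $Y_0$. A \emph{toric model} of $Y$ is a chain
\[
Y=Y^{(0)}\tr Y^{(1)}\tr\cdots\tr Y^{(r)}=T
\]
in which $T$ is toric.
\end{defn}

Since $H^2(Y)=H^2(Y_0)$, a transition gives an inclusion $H^2(Y)\subset H^2(Y')$ which preserves the canonical class, and dually a surjection $H_2(Y')\to H_2(Y)$. Given a toric model and Laurent series in $q$ indexed by the curve classes of $T$, their \emph{stepwise sum} $\sum^*$ is formed by summing over the fibres of $H_2(Y^{(r)})\to H_2(Y^{(r-1)})$, then over those of $H_2(Y^{(r-1)})\to H_2(Y^{(r-2)})$, and so on. We say that it \emph{converges} if in each of these sums only finitely many terms contribute to each power of $q$.

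Our toric models are built from a simple graph $G$ with vertices $1,\dots,m$ and edges numbered $1,\dots,\delta$. In $\PP^3$ with coordinates $(x:y:z:w)$, consider
\[
\Pi=\{y=0\},\qquad \Lambda=\{x=y=0\},\qquad o=\{x=y=z=0\}.
\]
Blow up $\delta$ infinitely near points along $\Lambda$, starting at $o$. The strict transform $S$ of $\Pi$ contains the strict transform $c_0$ of $\Lambda$, and exceptional curves $c_1,\dots,c_\delta$ numbered in order of appearance. Blowing up a curve in $S$ does not change the strict transform of $S$, so these curves can be blown up repeatedly. For $i=1,\dots,m$ in turn, perform the following \emph{round}:
\begin{enumerate}
\item blow up $c_0$;
\item for each edge $k$ not containing $i$, blow up $c_k,c_{k+1},\dots,c_\delta$.
\end{enumerate}
We call step (1), and each of the lists in step (2), a \emph{block}. The result is a smooth projective toric threefold $T_G$. Its rays are those of $\PP^3$, together with
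\[
e_1+je_2\ \ (1\le j\le m),\qquad e_3+k(e_1+e_2)+je_2\ \ \big(1\le k\le\delta,\ 0\le j\le (m-2)k\big).
\]
Exceptional classes will always mean total transforms. Let $H$ be the hyperplane class and $P_k$ the exceptional class of the $k$th point. Let $E_i$ be the sum of the exceptional classes of round $i$ and of the $P_k$ for the edges $k$ containing $i$.

\begin{thm}[\textbf{Blow-ups of $\PP^3$ have toric models}]\label{thm:toric}
Let $C\subset\PP^3$ be a nodal curve of degree $m$ with smooth components, and let $Y$ be obtained by blowing up these components in some order. Then $Y$ has a toric model $T_G$ for some graph $G$ on $m$ vertices.

If the components are lines $L_1,\dots,L_m$, then $G$ can be taken to be the graph of skew pairs. The exceptional class of $L_i$ is then $E_i$, and the chain of the model is
\begin{equation}\label{eq:chain}
\langle H,E_i\rangle\subset\langle H,E_i,P_k\rangle\subset\langle H,P_k,\text{blocks}\rangle\subset H^2(T_G),
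\end{equation}
where a block stands for the sum of its exceptional classes.
\end{thm}

\subsection{Box counting for compact Calabi-Yau threefolds}\label{sec:main}

We recall the weights of \cite{MNOP1,MNOP2}. Let $T$ be a smooth projective toric threefold. A torus-fixed point $\pi$ of $\Hilb^{\beta,n}(T)$ is a monomial ideal. It consists of a 3D partition $\pi_v$ for each fixed point $v\in T$, with asymptotics which match along the edges. Write $[\pi]=\beta$ and $|\pi|=n$. If $s_1,s_2,s_3$ are the tangent weights at $v$, put $t_i=e^{-s_i}$ and consider the rational function $F_v=\sum_{(a,b,c)\in\pi_v}t_1^at_2^bt_3^c$. A bar will reverse the signs of all weights. The \emph{vertex measure} is $\w(\pi):=\prod_a a^{-m_a}$, where
\[
\sum_a m_ae^{a}=\sum_v\Big(F_v-\frac{\overline F_v}{t_1t_2t_3}+F_v\overline F_v\,\frac{(1-t_1)(1-t_2)(1-t_3)}{t_1t_2t_3}\Big).
\]
For an equivariant class $\gamma$, the restriction of $\tau(\gamma)$ to $\pi$ is the power series
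\[
\tau_\pi(\gamma)=\sum_v\gamma|_v\;F_v\,\frac{(1-t_1)(1-t_2)(1-t_3)}{s_1s_2s_3}.
\]
For a series $\xi$ with homogeneous parts $\xi_k$, let $\mathsf c_j(\xi)$ denote the part of degree $j$ of $\exp\sum_{k\ge1}(-1)^{k-1}(k-1)!\,\xi_k$.

Now let $G$ have as vertices the sixteen pairs $(a,b)$ with $1\le a,b\le4$, listing those with $a\le b$ first. Join two pairs when they differ in both entries, so that $\delta=72$. On $T=T_G$ put
\[
H_1=H,\qquad H_2=4H-\sum_{a\le b}E_{ab},\qquad -K=4H-\sum_{a,b}E_{ab},
\]
and choose any equivariant lifts of these classes. For $i,j\in\{1,2\}$ define
\[
\mathsf r^i_\pi=1-\tfrac14\tau_\pi(-KH_i^2),\qquad \mathsf h^i_\pi=\tfrac14\tau_\pi(-KH_i),\qquad \mathsf p_\pi=\tau_\pi(-K),
\]
\begin{equation}\label{eq:kernel}
\mathsf E^{ij}(\pi,\eta)=\overline{\mathsf r}{}^i_\pi\,\mathsf p_\eta+\overline{\mathsf p}_\pi\,\mathsf r^j_\eta+4\,\overline{\mathsf h}{}^i_\pi\,\mathsf h^j_\eta-2\,\overline{\mathsf r}{}^i_\pi\,\mathsf r^j_\eta .
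\end{equation}
Let $\mathcal P_i(e,d)$ be the set of fixed points $\pi$ with $H_i\cdot[\pi]=e$ and $-K\cdot[\pi]=d$.

\begin{thm}[\textbf{Main Theorem}]\label{thm:main}
Define
\[
W_{ij}:=\sum_{e,e'\ge0}Q^{e+e'}\sum_{d\ge0}\ \stsum_{\pi\in\mathcal P_i(e,d)}\ \stsum_{\eta\in\mathcal P_j(e',d)}
q^{|\pi|+|\eta|-d}\;\w(\pi)\,\w(\eta)\;\mathsf c_{2d}\big(\mathsf E^{ij}(\pi,\eta)\big).
\]
Here one first adds the finitely many terms with given $[\pi],[\eta],|\pi|,|\eta|$, which gives a rational number. The classes in $\mathcal P_i(e,d)$ are then summed stepwise along the chain \eqref{eq:chain}, extended on the left by $\langle H_i,K\rangle\subset\langle H_1,H_2,K\rangle$.

All of these sums converge. If $X_5\subset\PP^4$ is a smooth quintic, then
\[
Z'(X_5)=\frac{W_{12}}{W_{12}|_{Q=0}} .
\]
In the same way $W_{11}$ gives $Z'$ of the double cover $X_8$ of $\PP^3$ branched along a smooth octic, and $W_{22}$ gives $Z'$ of the complete intersection $X_{2,4}\subset\PP^5$.
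\end{thm}

\begin{rem}
The theorem concerns numerical invariants. Deformation invariance is used throughout, so the method does not reach the cohomological invariants of \cite{Lei24}. Also, the fan of $T$ has $36884$ rays, so the formula is not a practical way to produce tables.

A stepwise sum sets the K\"ahler parameters of conifold curves equal to $1$. For non-compact Calabi-Yau threefolds this device is known in physics as Higgsing (see for example \cite{HKN}).
\end{rem}

\subsection{Gluing along a K3 surface and compact multibananas}

Let $X$ be a Calabi-Yau threefold with $h^{1,0}=h^{2,0}=0$. A \emph{Tyurin degeneration} of $X$ is a projective degeneration with smooth total space whose special fibre is a transverse union $Y_1\cup_DY_2$, where $D$ is a K3 surface which is anticanonical in both $Y_i$. The monodromy on $H^2(X)$ is unipotent and of finite order, hence trivial. So $H_2(X)$ injects into $H_2(Y_1\cup Y_2)$ by the local invariant cycle theorem, and we record curve classes in the latter space.

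Donaldson and Thomas \cite{DT} and Tyurin \cite{Tyu} proposed counting sheaves on $X$ by intersecting Lagrangians in a moduli space of sheaves on $D$. For ideal sheaves this is realised by the relative theory of Li and Wu \cite{LW}. We need a version with no relative spaces, because $D$ does not survive in the toric model. On a product of ordinary Hilbert schemes of $Y_1$ and $Y_2$, with universal ideal sheaves $\I_1$ and $\I_2$, consider the $K$-theory class
\[
\EE:=-R\mathrm{Hom}_D(\I_1|_D,\I_2|_D),
\]
where the restrictions are derived.

\begin{thm}[\textbf{Gluing formula}]\label{thm:glue}
For a Tyurin degeneration we have
\[
Z(X)=\sum_{d\ge0}\ \sum_{d_{\beta_1}=d_{\beta_2}=d}\ \sum_{n_1,n_2}Q^{\beta_1+\beta_2}q^{n_1+n_2-d}
\int_{[\Hilb^{\beta_1,n_1}(Y_1)]^{\vir}\times[\Hilb^{\beta_2,n_2}(Y_2)]^{\vir}}c_{2d}(\EE).
\]
\end{thm}

The formula is simplest when the $Y_i$ deform directly to toric threefolds. In Section \ref{sec:banana} we construct such an example $X_{\mathsf{mb}}$. It is a projective small resolution of a fibre product of two rational elliptic surfaces with four common $I_2$ fibres. Like the central fibre of the local multibanana $X_{(2,2)}$ of \cite{KL19,Lei24}, these four fibres come from small resolutions at the four corners of $I_2\times I_2$.

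Let $S_0$ be the toric surface whose rays are $(1,0),(2,1),(1,1)$ and their rotations through right angles. Let $T_0$ be obtained from the fan of $S_0\times\PP^1$ by star subdivision at the eight vectors $(\pm1,\pm1,\pm1)$. It has $22$ rays.

\begin{cor}[\textbf{Finite formula for the multibanana case}]\label{cor:banana}
The threefold $X_{\mathsf{mb}}$ has a Tyurin degeneration whose components both deform to $T_0$. The coefficient of $Q^\beta q^n$ in $Z(X_{\mathsf{mb}})$ is the finite sum
\[
\sum_{\beta_1+\beta_2=\beta}\ \sum_{\substack{[\pi]=\beta_1,\ [\eta]=\beta_2\\ |\pi|+|\eta|=n+d}}\w(\pi)\,\w(\eta)\;\mathsf c_{2d}\big(\mathsf E(\pi,\eta)\big).
\]
Here $\beta_i$ runs over the effective classes of $Y_i$ (including $0$) with $d:=d_{\beta_1}=d_{\beta_2}\ge0$, the monomial ideals $\pi,\eta$ are on $T_0$, and $\mathsf E$ is given by \eqref{eq:GRR}.
\end{cor}

\subsection{Structure of the article}
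\begin{itemize}
\item[-] Section \ref{sec:DT} proves Theorem \ref{thm:glue} and shows how a toric model turns it into a sum over monomial ideals.
\item[-] Section \ref{sec:toric} constructs the toric models, and proves Theorems \ref{thm:toric} and \ref{thm:main} and Corollary \ref{cor:banana}.
\end{itemize}

\section{Computation of DT theory}\label{sec:DT}

\subsection{Li and Wu's degeneration formula}

We rely on the following three results.

\begin{thm}[{\cite[\S1]{LW}, see also \cite[\S3.4]{MNOP2}}]\label{thm:LW}
Let $\mathcal X$ be a smooth fourfold, projective over a curve, with a special fibre which is a transverse union $Y_1\cup_DY_2$ of smooth threefolds, and with nearby fibre $X$. There are proper spaces $\Hilb^{\beta,n}(Y_i/D)$ of subschemes of expansions of $Y_i$ along $D$. They have virtual classes of dimension $d_\beta$ and morphisms $\ev$ to $\Hilb^{D\cdot\beta}(D)$. If $\Phi$ is a polynomial in the components of classes $\tau(\gamma)$ with $\gamma\in H^*(\mathcal X)$, then
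\[
\sum_\beta Q^\beta Z_\beta(X|\Phi)=\sum Q^{\beta_1+\beta_2}q^{n_1+n_2-k}\int_{\prod_i[\Hilb^{\beta_i,n_i}(Y_i/D)]^{\vir}}\Phi\cdot(\ev\times\ev)^*[\Delta].
\]
The sum is over $\beta_i,n_i$ with $k:=D\cdot\beta_1=D\cdot\beta_2\geq 0$, and $\Delta$ is the diagonal of $\Hilb^k(D)$. On the right, $\tau(\gamma)$ means $\tau(\gamma|_{Y_1})+\tau(\gamma|_{Y_2})$.
\end{thm}

As in \cite[\S4]{HL}, we allow $Y_2$ and $D$ to be disconnected.

\begin{thm}[{\cite[Thm.~1]{Mar}}]\label{thm:Mar}
If $D$ is a projective K3 surface, the diagonal of $\Hilb^d(D)$ has class $c_{2d}\big({-R\mathrm{Hom}_D(\I_1,\I_2)}\big)$.
\end{thm}

\begin{thm}[{\cite[Thm.~1.1]{KL13}}]\label{thm:KL}
If the obstruction sheaf of a perfect obstruction theory surjects onto the structure sheaf, then the virtual class is zero.
\end{thm}

\subsection{Analysis of a ruled threefold over a K3 surface}

Let $N$ be a line bundle on a projective K3 surface $D$, and let $p:P=\PP(N\oplus\O)\to D$ have fibre class $f$. Denote by $D_0$ and $D_\infty$ the disjoint sections with normal bundles $N$ and $N^{-1}$, so that $-K_P=D_0+D_\infty$. The next lemma is a twisted form of the vanishing which underlies the reduced theory of $K3\times\PP^1$ in \cite{MPT}.

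\begin{lem}\label{lem:ruled}
\begin{enumerate}
\item The Hilbert schemes of $P$, $P/D_0$ and $P/D_\infty$ in class $(df,n)$ are empty for $n<d$. For $n=d$ each is $\Hilb^d(D)$, with its fundamental class.
\item If $(\beta,n)$ is not of the form $(df,d)$, then $[\Hilb^{\beta,n}(P)]^{\vir}=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A subscheme $Z\subset P$ of class $df$ is supported on finitely many fibres. As a quotient of $\O_P(-D_0)$, the sheaf $\O_Z(-D_0)$ has $R^1p_*=0$. Hence $n-d=\chi(\O_Z(-D_0))\ge0$. Equality holds exactly when $Rp_*I_Z(-D_0)=0$, that is, when $I_Z=p^*J$ for an ideal $J$ on $D$. In this case $\Ext^i_P(I_Z,I_Z)_0=\Ext^i_D(J,J)_0$, so the moduli space is $\Hilb^d(D)$ and there are no obstructions.

In the relative case, apply this to each component of the expansion. The quantity $n-d$ is additive over the components, and stability forces it to be positive on each inserted component.

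(2) Let $\sigma$ be a generator of $T_{P/D}\otimes K_P\cong p^*K_D\cong\O_P$. Contracting $\sigma$ with the Atiyah class of the universal ideal sheaf gives an element of $\Ext^1(\I,\I\otimes K_P)$. By Serre duality this defines a homomorphism from the obstruction sheaf, whose fibres are $\Ext^2(I,I)_0$, to the structure sheaf.

Suppose that it vanishes at $I$. Then $\sigma\lrcorner\,\mathrm{At}(I)$ has zero traceless part, so it comes from $H^1(K_P)$. It therefore vanishes on each affine chart $U\times\Aff^1$ of $P$. If $x$ is the coordinate on $\Aff^1$, this says that $I$ has a connection $\nabla$ along $\partial_x$ on the chart. The map $\nabla-\partial_x:I\to\O$ is $\O$-linear. Since $I$ has codimension at least two, this map is multiplication by a function, and so $\partial_xI\subset I$.

In characteristic zero, an ideal of $\O_U[x]$ which is stable under $\partial_x$ is extended from $\O_U$. Thus $I=p^*J$ and $(\beta,n)=(df,d)$. In every other class the homomorphism is surjective, and Theorem \ref{thm:KL} applies.
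\end{proof}

\subsection{Proof of the gluing formula}

Let $\{\delta_a\}$ and $\{\delta^a\}$ be dual homogeneous bases of $H^*(D)$, and let $j_i:D\to Y_i$ be the inclusions. By Grothendieck-Riemann-Roch,
\begin{equation}\label{eq:GRR}
\ch\EE=-\int_D\Big(1-\sum_a\tau(j_{1*}\delta^a)\,\delta_a\Big)^{\!\vee}\Big(1-\sum_a\tau(j_{2*}\delta^a)\,\delta_a\Big)(1+2\,\pt),
\end{equation}
where $\vee$ acts by $(-1)^k$ in total degree $2k$. The degree zero component of $\tau(j_*\delta^a)$ depends only on $D\cdot\beta$.

Let $\DD=\bigoplus\DD_k$ be the polynomial ring on symbols for the components of positive degree of the $\tau(j_*\delta^a)$, graded by half the cohomological degree. Put
\[
\VV=\bigoplus_{d\ge0}\DD_d^{\,*},\qquad \mathsf F=\bigoplus_{d\ge0}H_{2d}\big(\Hilb^d(D)\big).
\]
When $D\cdot\beta_1=D\cdot\beta_2=d$, formula \eqref{eq:GRR} expresses $c_{2d}(\EE)$ as a universal element of $\DD\otimes\DD$. Its component in $\DD_d\otimes\DD_d$ is a bilinear form on $\DD_d^{\,*}$. Let $\langle\ ,\ \rangle$ be the orthogonal sum of these forms, and let $(\ ,\ )$ be the intersection form on $\mathsf F$. Integration of tautological classes defines $\iota:\mathsf F\to\VV$, and Theorem \ref{thm:Mar} gives
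\begin{equation}\label{eq:isometry}
\langle\iota v,\iota v'\rangle=(v,v').
\end{equation}

Take $N=N_{D/Y_1}$, so that $N_{D/Y_2}=N^{-1}$. Give each absolute or relative Hilbert scheme of $Y_i$ the weight $Q^\beta q^{n-d_\beta/2}$, and each one of $P$ the weight $Q^{p_*\beta}q^{n-d_\beta/2}$. These weights absorb the factor $q^{-k}$ of Theorem \ref{thm:LW} in all the degenerations below. Form the following weighted sums.
\begin{itemize}
\item The series $y_i$, with coefficients in $\mathsf F$, sums the classes $\ev_*[\Hilb^{\beta,n}(Y_i/D)]^{\vir}$.
\item The series $x_i$, with coefficients in $\VV$, sums the functionals on $\DD_{d_\beta}$ given by integration over $[\Hilb^{\beta,n}(Y_i)]^{\vir}$.
\item For $v\in\mathsf F$, the series $Av$ sums the functionals given by integration over $\ev^*v\cap[\Hilb^{\beta,n}(P/D_\infty)]^{\vir}$, with $\DD$ acting through $D_0$. This cycle has dimension $D_0\cdot\beta$.
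\item The series $Bv$ is defined like $Av$, with $D_0$ and $D_\infty$ exchanged.
\end{itemize}
Only effective classes $\gamma$ on $D$ occur in $A$ and $B$. The coefficient of $Q^\gamma$ shifts the grading by $\pm N\cdot\gamma$, and on each graded piece it is a finite matrix of Laurent series in $q^{1/2}$. So the compositions below are well defined.

Apply Theorem \ref{thm:LW} to the Tyurin degeneration, and to the degenerations of $Y_1$ and $Y_2$ to the normal cone of $D$. In the latter, $D$ specialises to the section of $P$ which is disjoint from $Y_i$. We obtain
\begin{equation}\label{eq:three}
Z(X)=(y_1,y_2),\qquad x_1=Ay_1,\qquad x_2=By_2 .
\end{equation}
Next degenerate $P$ to $P\cup P$, with insertions on both $D_0$ and $D_\infty$. By Lemma \ref{lem:ruled}, only the spaces $\Hilb^d(D)$ contribute to the absolute theory of $P$, and they have weight $1$. So for dual homogeneous bases $\{v_a\}$ and $\{v^a\}$ of $\mathsf F$ we have
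\begin{equation}\label{eq:tube}
\sum_aAv_a\otimes Bv^a=\sum_a\iota v_a\otimes\iota v^a .
\end{equation}

Define an operator $\mathsf k$ on $\mathsf F$ by $(\mathsf kv,v')=\langle Av,Bv'\rangle$. Using \eqref{eq:tube} twice, then \eqref{eq:isometry}, and then \eqref{eq:tube} once more gives
\begin{align*}
(\mathsf k^3v,v')&=\sum_{a,b}\langle Av,Bv^a\rangle\langle Av_a,Bv^b\rangle\langle Av_b,Bv'\rangle\\
&=\sum_{a,b}\langle Av,\iota v^a\rangle\langle\iota v_a,\iota v^b\rangle\langle\iota v_b,Bv'\rangle\\
&=\sum_{a}\langle Av,\iota v^a\rangle\langle\iota v_a,Bv'\rangle=(\mathsf k^2v,v').
\end{align*}
By Lemma \ref{lem:ruled}(1), the coefficients of $Q^0$ in $A$ and $B$ are $\iota+O(q)$. The coefficient of $Q^0$ in $\mathsf k$ is therefore $1+O(q)$, so $\mathsf k$ is invertible. Hence $\mathsf k=1$, and \eqref{eq:three} gives $\langle x_1,x_2\rangle=(y_1,y_2)=Z(X)$. This is Theorem \ref{thm:glue}. \qed

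\subsection{Conifold transitions and localisation}

By a \emph{descendent} on $Y$ we mean a polynomial in the components of classes $\tau(\gamma)$, where each $\gamma$ is given as a product of one or more classes in $H^2(Y)$. Under a transition $Y\tr Y'$ it defines a descendent on $Y'$. The next lemma rests on the dimension count of Li and Ruan \cite{LR}, which Hu and Li \cite[\S4]{HL} applied to flops in DT theory.

\begin{lem}\label{lem:conifold}
For a transition $Y\tr Y'$ there is a series $u\in1+q\,\QQ[[q]]$ such that, for every class $\beta$ and every descendent $\Phi$ on $Y$,
\[
\sum_{\beta'\mapsto\beta}Z_{\beta'}(Y'|\Phi)=u\cdot Z_\beta(Y|\Phi).
\]
Only finitely many $\beta'$ contribute to each power of $q$.
\end{lem}

\begin{proof}
By deformation invariance we may assume that $Y$ is a nearby fibre and that $Y'$ resolves $Y_0$, with exceptional curves $C_j$. Let $\overline Y$ be the blow-up of $Y_0$ at its nodes, with exceptional divisor $E=\bigsqcup E_j$.

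A base change of degree two, followed by the blow-up of the nodes, degenerates $Y$ to $\overline Y\cup_EV$, where $V$ is a disjoint union of quadric threefolds. Degeneration to the normal cone of $\bigsqcup C_j$ degenerates $Y'$ to $\overline Y\cup_EV'$, where the components of $V'$ are $\PP_{C_j}(\O(-1)^{\oplus2}\oplus\O)$. The classes in $\Phi$ come from $H^{>0}(Y_0)$. They therefore extend over both degenerations and vanish on $V$ and $V'$.

On both $V$ and $V'$ we have $-K=3E$. A relative virtual class with contact order $k$ has dimension $3k$, while $\Hilb^k(E)$ has dimension $2k$. So only $k=0$ contributes in Theorem \ref{thm:LW}. The curve class is then zero on $V$, and is of the form $\sum m_j[C_j]$ on $V'$. Let $u_0$ and $u'_{\mathbf m}$ be the corresponding relative series, and let $R_{\overline\beta}$ be the relative series of $\overline Y/E$ with insertion $\Phi$. Then
\[
Z_\beta(Y|\Phi)=u_0\sum_{\overline\beta\mapsto\beta}R_{\overline\beta},\qquad
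Z_{\beta'}(Y'|\Phi)=\sum_{\overline\beta+\sum m_j[C_j]=\beta'}u'_{\mathbf m}\,R_{\overline\beta},
\]
where $E_j\cdot\overline\beta=0$ for all $j$.

If $L$ is ample on $Y_0$ then $L-\eps E$ is ample on $\overline Y$ for small $\eps>0$. Hence only finitely many such $\overline\beta$ over $\beta$ are effective. A subscheme counted by $u'_{\mathbf m}$ is supported on the $C_j$ and finitely many points. Along $C_j$ its structure sheaf is filtered by quotients of the globally generated bundles $\mathrm{Sym}^l(\O(1)^{\oplus2})$, so its Euler characteristic is at least $\sum m_j$. Thus $\sum_{\mathbf m}u'_{\mathbf m}$ converges in $1+q\,\QQ[[q]]$, and we take $u=u_0^{-1}\sum_{\mathbf m}u'_{\mathbf m}$.
\end{proof}

Suppose that the components $Y_i$ of a Tyurin degeneration have toric models $T_i$. By hard Lefschetz, each class $j_{i*}\delta^a$ in \eqref{eq:GRR} is a polynomial without constant term in $H^2(Y_i)$. Choose such expressions, and choose equivariant lifts on $T_i$. Let $\mathsf E(\pi,\eta)$ be the result of replacing $\tau$ in \eqref{eq:GRR} by $\tau_\pi$ in the first factor and by $\tau_\eta$ in the second.

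\begin{prop}\label{prop:boxes}
There is a series $u\in1+q\,\QQ[[q]]$ such that
\[
u\cdot Z(X)=\sum_{d\ge0}\ \sum_{d_{\beta_1}=d_{\beta_2}=d}Q^{\beta_1+\beta_2}\stsum_{[\pi]\mapsto\beta_1}\ \stsum_{[\eta]\mapsto\beta_2}q^{|\pi|+|\eta|-d}\,\w(\pi)\,\w(\eta)\,\mathsf c_{2d}\big(\mathsf E(\pi,\eta)\big),
\]
and the stepwise sums converge. If each $Y_i$ deforms to $T_i$, then $u=1$.
\end{prop}

\begin{proof}
For fixed $d$, the class $c_{2d}(\EE)$ is a finite sum of products $\Phi\otimes\Psi$ of descendents. Apply Lemma \ref{lem:conifold} to each factor in Theorem \ref{thm:glue}, once for each transition. This leaves integrals over products of Hilbert schemes of $T_1$ and $T_2$.

On a toric threefold the fixed points $\pi$ are isolated and their obstruction theory has no fixed part. Their virtual normal bundle has the character displayed in Section \ref{sec:main} \cite[\S4]{MNOP1}. So virtual localisation \cite{GP} evaluates each integral as a sum over pairs $(\pi,\eta)$ with weight $\w(\pi)\w(\eta)$. The spaces are projective and the integrand has degree equal to the virtual dimension, so the sum is independent of the equivariant parameters and of the lifts.
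\end{proof}

\section{Toric calculations}\label{sec:toric}

\subsection{Blowing up a degenerating curve}

All families in this section have parameter $\eps$ and are considered near $\eps=0$. Given a smooth surface $S$ in a smooth threefold $W$, and smooth curves $C_1,\dots,C_r\subset S$, define $\Bl(W,S;C_1,\dots,C_r)$ as follows. Blow up $C_1$, identify the strict transform of $S$ with $S$, blow up $C_2$, and so on. Repetitions are allowed.

Let $\mathcal W$ be a smooth projective family of rational threefolds. Call a family of curves $\mathcal C\subset\mathcal W$ a \emph{splitting} if its total space is smooth and its special fibre is a nodal curve with smooth components.

\begin{lem}\label{lem:split}
\begin{enumerate}
\item A splitting gives a transition from $\Bl_{C_\eps}W_\eps$ to the successive blow-up of $W_0$ along the components of $C_0$, in any order. The exceptional class maps to the sum of the exceptional classes.
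\item Let $\mathcal S\subset\mathcal W$ be a smooth family of surfaces containing splittings $\mathcal C_1,\dots,\mathcal C_r$. There is a transition from $\Bl(W_\eps,S_\eps;C_{1,\eps},\dots,C_{r,\eps})$ to the threefold obtained from $(W_0,S_0)$ by replacing each $C_{i,\eps}$ with the list of components of $C_{i,0}$.
\end{enumerate}
\end{lem}

\begin{proof}
At a node of $C_0$ choose local coordinates with $\mathcal C=\{y=uv-\eps=0\}$. In case (2) we may also take $\mathcal S=\{y=0\}$. The blow-up of $\mathcal W$ along $\mathcal C$ is smooth, and has the two charts
\[
\eps=uv-ya\qquad\text{and}\qquad y=(uv-\eps)b .
\]
Its special fibre has one node in the first chart, and the family is smooth in the second.

Locally the special fibre is toric, with cones
\[
\langle e_u,e_v,e_u+e_y,e_v+e_y\rangle\qquad\text{and}\qquad\langle e_y,e_u+e_y,e_v+e_y\rangle.
\]
Blowing up the two branches in succession adds a diagonal to the first cone. It is therefore a small resolution, and the ideal $(y,uv)$ vanishes to order one on both exceptional divisors. This proves (1).

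The strict transform of $\mathcal S$ is $\{b=0\}$. It is isomorphic to $\mathcal S$ and misses the nodes. So the next blow-up takes place where the family is smooth, and (2) follows by induction.
\end{proof}

\subsection{Construction of the toric model}

We prove Theorem \ref{thm:toric}. Choose the coordinates $(x:y:z:w)$ generally with respect to $C$. We will scale $y$, $x$ and $z$ to zero in turn.

\medskip\noindent\emph{Step 1: moving the curve into $\Pi$.}
Apply $y\mapsto\eps y$ to $C$, and blow up the closures in $\PP^3\times\Aff^1$ of the resulting families of components, in the given order. At $\eps=0$ the curve becomes its projection $\overline C\subset\Pi$, which is nodal. Near the image of a node of $C$ the configuration is locally constant in $\eps$, so the blown-up family is smooth there.

Let $p_1,\dots,p_\delta$ be the other nodes of $\overline C$. Near $p_k$ the two branches have equations
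\[
\{u=y=0\}\qquad\text{and}\qquad\{v=y-\eps=0\}
\]
in suitable local coordinates. These surfaces are transverse in the fourfold. So blowing them up in either order, or together, gives the same smooth fourfold. It has a chart $y=ua$, $y-\eps=vb$ in which $\eps=ua-vb$, and in the other charts $\eps$ has no critical point.

Locally the special fibre is toric. It has three smooth cones and the cone
\[
\langle e_y,\ e_u+e_y,\ e_v+e_y,\ e_u+e_v+e_y\rangle .
\]
Adding the diagonal from $e_y$ to $e_u+e_v+e_y$ gives the fan obtained by blowing up $p_k$ and then the strict transforms of the two branches. Hence
\begin{equation}\label{eq:step1}
Y\tr\Bl(W,S;\widetilde C_1,\dots,\widetilde C_r).
\end{equation}
Here $W$ is the blow-up of $\PP^3$ at the $p_k$, while $S$ and the $\widetilde C_i$ are the strict transforms of $\Pi$ and of the components of $\overline C$. The ideal $(u,y)$ has order one along $P_k$. So the exceptional class of $C_i$ maps to that of $\widetilde C_i$, plus one copy of $P_k$ for each of its branches through $p_k$.

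\medskip\noindent\emph{Step 2: breaking the curve into lines.}
This step is omitted if $C$ is a union of lines. Irreducible nodal plane curves of given degree and genus form an irreducible variety \cite{Har}. By Severi's classical result the nodes of a plane curve can be smoothed independently, and to first order. So the closure of this variety contains a general union of lines.

Apply this to each component of $\overline C$, keeping the components transverse to each other and carrying the marked nodes $p_k$ along. After a deformation we obtain a family whose special fibre is a union of $m$ general lines $\overline L_1,\dots,\overline L_m$, and in which each new node is smoothed to first order. Blow up the sections $p_k$. The strict transforms of the components are splittings, so Lemma \ref{lem:split}(2) gives a transition to $\Bl(W,S;\widetilde L_1,\dots,\widetilde L_m)$.

Each $p_k$ now lies on exactly two of the lines, and this defines the graph $G$. If $C$ is a union of lines, $G$ is the graph of skew pairs.

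\medskip\noindent\emph{Step 3: moving the lines onto $\Lambda$.}
In the chart $w=1$ of $\Pi$, write $\overline L_i=\{x=\lambda_i(z)\}$ and $p_k=(x_k,z_k)$. For general coordinates the $z_k$ are distinct. Apply $x\mapsto\eps x$ and blow up the disjoint sections $(\eps x_k,z_k)$. In the chart $x-\eps x_k=(z-z_k)\xi$ of the blown-up plane, the $i$th line has equation
\[
(z-z_k)\,\xi=\eps\,\big(\lambda_i(z)-x_k\big).
\]
If $p_k\in\overline L_i$, we divide by $z-z_k$ to get the strict transform, which is a smooth family here. Otherwise the right side is $\eps$ times a unit.

So the strict transform of the $i$th line is a splitting with special fibre
\[
\widetilde\Lambda+\sum_{k\,:\,p_k\notin\overline L_i}\ell_k,
\]
where $\ell_k\subset S$ is the exceptional curve over $p_k$. Lemma \ref{lem:split}(2) gives a transition. After it the points $p_k$ are distinct points of $\Lambda$, and every centre is $\widetilde\Lambda$ or one of the $\ell_k$.

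\medskip\noindent\emph{Step 4: moving the points to $o$.}
Blow up the sections $z=\eps z_k$ of $\Lambda\times\Aff^1$ in the order $k=1,\dots,\delta$, each time on the strict transform of $\Lambda\times\Aff^1$. This gives a smooth family of pairs $(W_\eps,S_\eps)$. Its special fibre is the blow-up of $\delta$ infinitely near points from Section \ref{sec:models}, and $\widetilde\Lambda$ specialises smoothly to $c_0$.

Just before the $l$th blow-up, the family of surfaces has coordinates $(\xi,z)$ near its centre, with $x=\xi\prod_{k<l}(z-\eps z_k)$. For $k<l$, the family of curves $\ell_k$ is $\{z=\eps z_k\}$. In the chart $z-\eps z_l=\xi\zeta$ of the $l$th blow-up it becomes
\[
\xi\zeta=\eps\,(z_k-z_l).
\]
Therefore $\ell_k$ forms a splitting with special fibre $c_k+c_{k+1}+\dots+c_\delta$. Lemma \ref{lem:split}(2) now gives a transition to $T_G$.

For a union of lines, Steps 1, 3 and 4 give the three inclusions of \eqref{eq:chain}. The description of $E_i$ follows from \eqref{eq:step1} and Lemma \ref{lem:split}(1). This proves Theorem \ref{thm:toric}. \qed

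\subsection{Proof of the main theorem}

Let $Y_1$ be the blow-up of $\PP^3$ along a smooth intersection of two quartics. Let $Y_2$ be the blow-up of a smooth quartic threefold along a smooth plane section. Each $Y_i$ is fibred over $\PP^1$ by anticanonical quartic K3 surfaces, and $H^2(Y_i)$ is spanned by $K$ and the hyperplane class.

\begin{lem}\label{lem:halves}
The threefold $T$ of Section \ref{sec:main} is a toric model of both $Y_1$ and $Y_2$. The hyperplane class of $Y_i$ maps to $H_i$, and the chain is the one in Theorem \ref{thm:main}.
\end{lem}

\begin{proof}
Let $M$ be a $4\times5$ matrix of linear forms on $\PP^3$, with columns numbered $0,\dots,4$. Let $F_k$ be the minor omitting column $k$. Let $C$ be the locus where $M$ drops rank, and $\Gamma$ the locus where its three middle columns drop rank. Both are subschemes of $\{F_0=F_4=0\}$, and set-theoretically they cover it.

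First take the matrix $M_0$ of the equations $l_kz_{k-1}=m_kz_k$ for $1\le k\le4$, where $l_k$ and $m_k$ are general linear forms. Then $F_k=\pm\, l_1\cdots l_k\,m_{k+1}\cdots m_4$. So $\{F_0=F_4=0\}$ is the nodal union of the sixteen lines $L_{ab}=\{l_a=m_b=0\}$, whose graph of skew pairs is $G$. The determinantal curves $C$ and $\Gamma$ are Cohen-Macaulay, and
\[
C=\bigcup_{a\le b}L_{ab},\qquad \Gamma=\bigcup_{a>b}L_{ab}.
\]

At most three of the eight forms vanish at any point, so neither rank ever drops by more than one. Hence for $M=M_0+\eps M_1$ with $M_1$ general, the two degeneracy loci have smooth total spaces and are splittings. At a point of $C\cap\Gamma$, the family $\{F_0=F_4=0\}$ is a reducible deformation of a node, so it is locally trivial.

It follows that for general $M$ the curves $C$ and $\Gamma$ are smooth with nodal union. Let $Y^*$ be obtained by blowing up $C$ and then $\Gamma$. Applying Lemma \ref{lem:split}(1) at the nodes of each of the two splittings gives a transition from $Y^*$ to the blow-up of the sixteen lines, with those in $C$ first. By Theorem \ref{thm:toric}, $T$ is a toric model of $Y^*$, and $H^2(Y^*)=\langle H_1,H_2,K\rangle$.

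A general deformation of $F_0$ and $F_4$ is a splitting with special fibre $C\cup\Gamma$. This gives $Y_1\tr Y^*$.

Finally, $\Bl_C\PP^3=\{(x,z)\in\PP^3\times\PP^4\,|\,M(x)z=0\}$. Its projection to $\PP^4$ is given by the class $H_2$. It is the standard small resolution of a general determinantal quartic threefold, which has $20$ nodes. The plane $z_0=z_4=0$ misses the nodes, and its preimage is the strict transform of $\Gamma$. Smooth the quartic in a general pencil and blow up its section by this plane. This gives $Y_2\tr Y^*$.
\end{proof}

We now exhibit the Tyurin degenerations. Let $\Sigma=\{s_1s_1'=\eps\,s_0s_0'\}\subset\PP^1\times\PP^1\times\Aff^1$, a smooth surface, and let $F,F',F''$ be general quartics. Consider the families
\begin{align*}
\{s_0F+s_1F'=s_0'x_0+s_1'x_1=0\}&\subset\PP^4\times\Sigma,\\
\{s_0s_0'F+s_1s_0'F'+s_0s_1'F''=0\}&\subset\PP^3\times\Sigma,\\
\{F=s_0x_0+s_1x_1=s_0'x_2+s_1'x_3=0\}&\subset\PP^5\times\Sigma.
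\end{align*}
Each is smooth over $\Sigma$ near the point $s_1=s_1'=0$, where the fibre is a quartic K3 surface $D$. They are Tyurin degenerations with special fibres $Y_1\cup Y_2$, $Y_1\cup Y_1$ and $Y_2\cup Y_2$, up to deformation of the components. Their general fibres $\widetilde X$ are small resolutions of the threefolds
\[
\{x_0F=\eps\,x_1F'\},\qquad\{w^2=F^2-4\eps F'F''\},\qquad\{F=x_0x_2-\eps\,x_1x_3=0\},
\]
which have $16$, $64$ and $4$ nodes. General pencils through these give transitions $X\tr\widetilde X$ for $X=X_5$, $X_8$ and $X_{2,4}$ respectively. A curve class on $\widetilde X$ or on $Y_i$ is determined by its degree and by its intersection number $d$ with the K3 fibre.

The image of $H^*(Y_i)$ in $H^*(D)$ is spanned by $1$, the hyperplane class $h$, and $\pt=h^2/4$. Hence
\[
\ch(\I|_D)=\mathsf r^i-\mathsf h^i\,h-\mathsf p\,\pt,
\]
where $\mathsf r^i,\mathsf h^i,\mathsf p$ are the descendents of Section \ref{sec:main}. Substituting in \eqref{eq:GRR} gives
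\[
\mathsf E(\pi,\eta)=-\int_D\big(\overline{\mathsf r}{}^i_\pi+\overline{\mathsf h}{}^i_\pi h-\overline{\mathsf p}_\pi\pt\big)\big(\mathsf r^j_\eta-\mathsf h^j_\eta h-\mathsf p_\eta\pt\big)(1+2\,\pt)=\mathsf E^{ij}(\pi,\eta).
\]

By Lemma \ref{lem:halves} and Proposition \ref{prop:boxes}, the part of $W_{ij}$ with fixed $e+e'$ and $d$ converges. It equals $u\cdot Z_{(e+e',d)}(\widetilde X|1)$ for a single series $u\in1+q\,\QQ[[q]]$. Negative $e$ or $e'$ would contribute zero, as the hyperplane class is nef on $Y_i$.

Lemma \ref{lem:conifold}, applied to $X\tr\widetilde X$, shows that the sum over $d$ converges and that $W_{ij}=u'\cdot Z(X)$ with $u'\in1+q\,\QQ[[q]]$. Dividing by the value at $Q=0$ removes $u'$ and proves Theorem \ref{thm:main}. \qed

\subsection{Finite formula for the multibanana case}\label{sec:banana}

Let $A_0,A_1,B_0,B_1$ be general quadratic polynomials in $s$. Let $R\to\PP^1_b$ be the rational elliptic surface obtained by blowing up the base points of the pencil
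\[
(A_0+bA_1)\,r^2=B_0+bB_1\qquad\text{on }\PP^1_r\times\PP^1_s .
\]
The eight base points lie in pairs on the four lines $A_0B_1=A_1B_0$. The strict transforms $C_1,\dots,C_4$ of these lines are $(-2)$-curves, and lie in $I_2$ fibres $C_j\cup C_j'$ over points $b_j$. The fibres over $0$ and $\infty$ are smooth. Exchanging the two roots $s$ of the equation is an involution of $R$ which swaps $C_j$ and $C_j'$.

The map $(\alpha,\mu,\kappa)\mapsto\mu^2-\alpha\kappa$, from triples of quadratic polynomials in $b$ to quartic ones, is a submersion at $(1,b,b^2)$. So over an \'etale neighbourhood of $\eps=0$ we can deform this triple in such a way that $\mu^2-\alpha\kappa=\eps\prod_j(b-b_j)$. Let $R_\eps$ be the double cover
\[
w^2=\alpha z^4-2\mu z^2+\kappa
\]
of $\PP^1_b\times\PP^1_z$, and consider the family of fibre products $R\times_{\PP^1}R_\eps$. Its special fibre consists of two copies of $R\times\PP^1_z$, which meet along the anticanonical K3 surface $D=\{z^2=b\}$.

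Put $u,v=\alpha z^2-\mu\pm\sqrt\alpha\,w$. Near $D$ the family has equation
\[
uv=\eps\prod_j(b-b_j),
\]
and there is a similar equation at $b=\infty$, with $\kappa$ in the role of $\alpha$. So the total space is smooth away from the fibres $b=b_j$. At a point of $D$ over $C_j\cap C_j'$ it is $uv=\eps xy$, where $C_j=\{x=0\}$ and $C_j'=\{y=0\}$.

Over $b_j$ the fibre of $R_\eps$ has the two components $u=0$ and $v=0$. So $\{x=u=0\}$ and $\{y=v=0\}$ are global Weil divisors. Blow up the first and then the second, for each $j$. The resulting charts are
\[
v=\eps x'y,\qquad u'=\eps y',\qquad u'v'=\eps,
\]
and they are smooth. We obtain a Tyurin degeneration, and define $X_{\mathsf{mb}}$ to be its general fibre. Its component $Y_1$ is the blow-up of $R\times\PP^1$ along the eight disjoint curves $C_j\times\{\pm\sqrt{b_j}\}$. Its component $Y_2$ is the blow-up along the curves $C_j'\times\{\pm\sqrt{b_j}\}$. Both are rational, so $h^{1,0}(X_{\mathsf{mb}})=h^{2,0}(X_{\mathsf{mb}})=0$. The involution of $R$ identifies $Y_2$ with $Y_1$.

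It remains to deform $Y_1$ to $T_0$. Move the eight base points to general positions on their four lines. On each line, contract one of the two exceptional curves and then the image of $C_j$. The resulting surface is the elementary transform of $\PP^1\times\PP^1$ at four general points, which is again $\PP^1\times\PP^1$. This presents the deformed $R$ as the blow-up of $\PP^1\times\PP^1$ at four pairs of infinitely near points, with the $C_j$ as the exceptional $(-2)$-curves.

Move these pairs to the four torus-fixed points, with torus-invariant tangent directions chosen in rotation. The surface becomes $S_0$, and the $C_j$ become the curves with rays $(\pm1,\pm1)$. Finally, for each $j$ move the two points $\pm\sqrt{b_j}$ to $0$ and $\infty$. The eight centres stay smooth and disjoint throughout, so $Y_1$ deforms to $T_0$.

Proposition \ref{prop:boxes} now applies with $u=1$. Since $Y_1\cup Y_2$ is projective, a class $\beta$ has only finitely many effective decompositions $\beta_1+\beta_2$. For each of them $|\pi|$ and $|\eta|$ are bounded below, so finitely many pairs $(\pi,\eta)$ have $|\pi|+|\eta|=n+d$. This proves Corollary \ref{cor:banana}. \qed

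\begin{rem}
Translating $b$ on one factor of the fibre product smooths its sixteen nodes to first order. This is a transition from Schoen's threefold \cite{Sch} to $X_{\mathsf{mb}}$. Schoen's threefold is in turn a small resolution of a nodal bicubic in $\PP^2\times\PP^2$. By Lemma \ref{lem:conifold}, the sums on $T_0$ therefore also give the reduced partition functions of Schoen's threefold and of the smooth bicubic.
\end{rem}

\begin{thebibliography}{MNOP06b}

\bibitem[Bry21]{Bry} J. Bryan, \emph{The Donaldson-Thomas partition function of the banana manifold}, Algebr. Geom. \textbf{8} (2021), 133--170.

\bibitem[DT98]{DT} S. Donaldson and R. Thomas, \emph{Gauge theory in higher dimensions}, The geometric universe, Oxford Univ. Press, 1998, 31--47.

\bibitem[GP99]{GP} T. Graber and R. Pandharipande, \emph{Localization of virtual classes}, Invent. Math. \textbf{135} (1999), 487--518.

\bibitem[Har86]{Har} J. Harris, \emph{On the Severi problem}, Invent. Math. \textbf{84} (1986), 445--461.

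\bibitem[HJKOV19]{HJKOV} H. Hayashi, P. Jefferson, H.-C. Kim, K. Ohmori and C. Vafa, \emph{SCFTs, holography, and topological strings}, arXiv:1905.00116.

\bibitem[HKN14]{HKN} H. Hayashi, H.-C. Kim and T. Nishinaka, \emph{Topological strings and 5d $T_N$ partition functions}, J. High Energy Phys. (2014), no.~6, 014.

\bibitem[HL12]{HL} J. Hu and W.-P. Li, \emph{The Donaldson-Thomas invariants under blowups and flops}, J. Differential Geom. \textbf{90} (2012), 391--411.

\bibitem[KL13]{KL13} Y.-H. Kiem and J. Li, \emph{Localizing virtual cycles by cosections}, J. Amer. Math. Soc. \textbf{26} (2013), 1025--1050.

\bibitem[KL19]{KL19} A. Kanazawa and S.-C. Lau, \emph{Local Calabi-Yau manifolds of type $\tilde A$ via SYZ mirror symmetry}, J. Geom. Phys. \textbf{139} (2019), 103--138.

\bibitem[Lei20]{Lei20} O. Leigh, \emph{Unweighted Donaldson-Thomas theory of the banana 3-fold with section classes}, Q. J. Math. \textbf{71} (2020), 867--942.

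\bibitem[Lei24]{Lei24} O. Leigh, \emph{Instantons and multibananas: Relating elliptic genus and cohomological Donaldson-Thomas theory}, arXiv preprint, 2024.

\bibitem[LR01]{LR} A.-M. Li and Y. Ruan, \emph{Symplectic surgery and Gromov-Witten invariants of Calabi-Yau 3-folds}, Invent. Math. \textbf{145} (2001), 151--218.

\bibitem[LW15]{LW} J. Li and B. Wu, \emph{Good degeneration of Quot-schemes and coherent systems}, Comm. Anal. Geom. \textbf{23} (2015), 841--921.

\bibitem[Mar02]{Mar} E. Markman, \emph{Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces}, J. Reine Angew. Math. \textbf{544} (2002), 61--82.

\bibitem[MNOP06a]{MNOP1} D. Maulik, N. Nekrasov, A. Okounkov and R. Pandharipande, \emph{Gromov-Witten theory and Donaldson-Thomas theory. I}, Compos. Math. \textbf{142} (2006), 1263--1285.

\bibitem[MNOP06b]{MNOP2} D. Maulik, N. Nekrasov, A. Okounkov and R. Pandharipande, \emph{Gromov-Witten theory and Donaldson-Thomas theory. II}, Compos. Math. \textbf{142} (2006), 1286--1304.

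\bibitem[MP06]{MP} D. Maulik and R. Pandharipande, \emph{A topological view of Gromov-Witten theory}, Topology \textbf{45} (2006), 887--918.

\bibitem[MPT10]{MPT} D. Maulik, R. Pandharipande and R. Thomas, \emph{Curves on K3 surfaces and modular forms}, J. Topol. \textbf{3} (2010), 937--996.

\bibitem[Pie26]{Pie} S. Pietromonaco, \emph{Gromov-Witten theory of the banana manifold in base degree one}, arXiv:2612.21474.

\bibitem[PP17]{PP} R. Pandharipande and A. Pixton, \emph{Gromov-Witten/Pairs correspondence for the quintic 3-fold}, J. Amer. Math. Soc. \textbf{30} (2017), 389--449.

\bibitem[Sch88]{Sch} C. Schoen, \emph{On fiber products of rational elliptic surfaces with section}, Math. Z. \textbf{197} (1988), 177--199.

\bibitem[Tho00]{Tho} R. Thomas, \emph{A holomorphic Casson invariant for Calabi-Yau 3-folds, and bundles on K3 fibrations}, J. Differential Geom. \textbf{54} (2000), 367--438.

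\bibitem[Tyu04]{Tyu} A. Tyurin, \emph{Fano versus Calabi-Yau}, The Fano Conference, Univ. Torino, 2004, 701--734.

\end{thebibliography}

\end{document}
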